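\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\den}{\operatorname{den}}

\begin{document}

\title[Strong approximation of the ASEP]{Optimal strong approximation of the ASEP height function by the Airy$_2$ process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the height function of the ASEP with step initial condition at a large time $N$. When space is scaled by $N^{2/3}$ and height by $N^{1/3}$, it is known to converge to the Airy$_2$ process. We find the speed of this convergence. For every asymmetry and every direction inside the rarefaction fan, the two processes can be coupled on a compact interval so that their expected uniform distance is $O(N^{-1/3}\log N)$, and no coupling achieves a smaller order. The proof uses the Hall--Littlewood weights to remove the left jumps at a logarithmic cost, and then compares an exact formula for the probability of a TASEP profile with its Brownian counterpart.
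\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The ASEP and the Airy$_2$ process}
This paper determines, in Theorem \ref{TMain}, the order of the error in the functional limit theorem for the asymmetric simple exclusion process (ASEP) with step initial data. In unscaled terms, on a window of length $N^{2/3}$ the height function can be kept within distance $\log N$ of a rescaled Airy$_2$ process, and not closer.

\subsubsection{Background and literature}
The one-point fluctuations of the ASEP were found by Tracy and Widom \cite{TW}. Corwin and Dimitrov \cite[Theorem 1.1]{CD} proved that the height profile is tight on the spatial scale $N^{2/3}$, and that its subsequential limits are absolutely continuous with respect to a Brownian bridge. They conjectured that the limit is the Airy$_2$ process, as it is for determinantal models \cite{PS,J03}, including the totally asymmetric process (TASEP) \cite{MQR}. The conjecture is now a theorem. We refer to Quastel and Sarkar \cite{QS}, and to Aggarwal, Corwin and Hegde \cite{ACH,ACH2}, whose proof uses the characterization of the Airy line ensemble in \cite{AH}. The comparison of the limit with Brownian motion was made quantitative in \cite{CHH,Dau}.

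These convergence theorems give no rate. Finite time errors have been studied for one-point laws, for example in \cite{ElK,FF}, but we know of no earlier rate for the law of the whole profile, even for the TASEP. Our model is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, which couples $n$ steps of a random walk to a Brownian motion with error $O(\log n)$.

\subsubsection{Our main result}
Particles on $\ZZ$ attempt right jumps at rate $1$ and left jumps at rate $q\in[0,1)$, and an attempt succeeds if its target is empty. Initially the occupied sites are those of $\ZZ_{\le0}$. Let $\mathfrak h_T(x)$ be the number of particles in $[x,\infty)$ at time $T$ for $x\in\ZZ$, interpolated linearly. For $\alpha\in(-1,1)$ put $\rho=(1-\alpha)/2$, $\chi=\rho(1-\rho)$ and
\[
f_N(s)=\chi^{-2/3}N^{-1/3}\Big(\rho^2N-\rho sN^{2/3}+\tfrac14s^2N^{1/3}-\mathfrak h_{N/(1-q)}(\alpha N+sN^{2/3})\Big).
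\]
This is the process $f_N^{ASEP}$ of \cite{CD}. Let $\mathcal A$ be the stationary Airy$_2$ process.

\begin{theorem}\label{TMain}
Fix $q\in[0,1)$, $\alpha\in(-1,1)$ and $r>0$. Given a coupling of $f_N$ and $\mathcal A$, set
\[
d_N=\sup_{|s|\le r}\big|f_N(s)-\mathcal A\big(s/(2\chi^{1/3})\big)\big|.
\]
There are constants $c,C>0$, depending only on $q,\alpha,r$, with the following properties.
\begin{enumerate}
\item For all large $N$ there is a coupling with $\EE\, d_N\le CN^{-1/3}\log N$.
\item For every sequence of couplings, $\PP(d_N\ge cN^{-1/3}\log N)\to1$ as $N\to\infty$.
\end{enumerate}
In particular, the $1$-Wasserstein distance between the two laws on $C[-r,r]$, with the uniform norm, has exact order $N^{-1/3}\log N$.
\end{theorem}

The upper bound concerns the mean of $d_N$; we do not prove exponential tails as in \cite{KMT}. The stochastic six vertex model, which is also considered in \cite{CD}, is not treated here.

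\subsection{Ideas of the proof}

\subsubsection{Removing the left jumps}
After a time change, the generators of the ASEP and the TASEP differ by a multiple of the symmetric exclusion generator. As in \cite{QS}, we run one process until time $s$ and the other afterwards, and differentiate in $s$. The derivative involves the differences $\mu_s(h)-\mu_s(h^x)$, where $\mu_s$ is the law of the ASEP and $h^x$ is the profile $h$ raised at the site $x$. We use the Hall--Littlewood weight of \cite{CD} to show that these differences are nonnegative and decrease with $h$. The chance that a change at $x$ is still visible at the final time can then be bounded by a ballot estimate on each side of $x$. A similar two-sided estimate is used for last passage geodesics in \cite{BBS}.

\subsubsection{The probability of a TASEP profile}
The probability that the TASEP height follows a given path on a window is the random walk probability of that path times a Fredholm minor. Its kernel is a hitting kernel of the type introduced in \cite{CQR,BCR,MQR}. We apply the coupling of \cite{KMT} twice, to the path itself and to the walk inside the kernel. The usual continuity bounds for determinants are too weak on low paths to give the exact rate. We get around this by showing that the first two minors of the limiting determinant are very small on such paths.

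\subsubsection*{Outline}
Section \ref{S2} sets up notation and states the results that we quote. In Section \ref{S3} we deduce Theorem \ref{TMain} from Propositions \ref{PA} and \ref{PT}. The first is proved in Section \ref{S5}, using the lemmas of Section \ref{S4}. The second is reduced in Section \ref{S6} to three key lemmas, which are proved in Section \ref{S7}.

\section{Definitions, notation and known results}\label{S2}

Positive constants $c,C$ may change from line to line. They may depend on $q$, $\alpha$, $r$ and on the order of a moment. We write $v^+=\max(v,0)$, and $\|f\|$ for the uniform norm of a path $f$.

\subsection{Height functions}
Let $h_t(x)=\mathfrak h_{t/(1-q)}(x+1)$ for $x\in\ZZ$, so that $h_0(x)=(-x)^+$. We write $h^q_t$ when $q$ has to be specified. The state space $\cY$ consists of the functions $h:\ZZ\to\ZZ$ that equal $h_0$ outside a finite set and satisfy $\eta_x:=h(x-1)-h(x)\in\{0,1\}$. Its smallest element is $h_0$. Let $\cY_x$ be the set of $h$ with $(\eta_x,\eta_{x+1})=(1,0)$. Such an $h$ can be \emph{raised} at $x$ to $h^x=h+\mathbf 1_{\{x\}}$, and $h^x$ can be \emph{lowered} to $h$. With $\beta=q/(1-q)$, the process $h_t$ is raised at rate $1+\beta$ and lowered at rate $\beta$ wherever this is possible. We set $\mu_t(h)=\PP(h_t=h)$, and write
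\[
\den_h[x,x']=\frac{h(x)-h(x')}{x'-x}
\]
for the density of particles in $(x,x']$.

\subsection{One-point bounds}
Let $H(v)=(1-v)^2/4$ for $|v|\le1$ and $H(v)=(-v)^+$ otherwise. The function $\varrho=-H'$ is nonincreasing and Lipschitz.

\begin{lemma}\label{LOne}
Let $t\ge1$, $x\in\ZZ$ and $\bar h=tH(x/t)$. Then $\|h_t(x)-\bar h\|_{L^p}\le Ct^{1/3}$ for each $p\ge1$. If $q=0$ and $0\le\theta\le t^{2/3}$, then also
\begin{equation}\label{tails}
\PP\big(h_t(x)\ge\bar h+\theta t^{1/3}\big)\le Ce^{-c\theta^3},\qquad
\PP\big(h_t(x)\le\bar h-\theta t^{1/3}\big)\le Ce^{-c\theta^{3/2}}.
\end{equation}
\end{lemma}
\begin{proof}
By particle--hole symmetry we may take $x\ge0$. Suppose first that $q=0$. For $m\ge1$ we have $\PP(h_t(x)\ge m)=\PP(\lambda_m\le t)$, where $\lambda_m$ is the top eigenvalue of the complex Wishart ensemble with dimensions $m$ and $m+x$ \cite{J00}. Put $E_m=(\sqrt m+\sqrt{m+x})^2$ and $R_m=\sqrt{m(m+x)}$. By \cite[Theorem 2]{LR}, for $0<v\le1$,
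\[
\PP(\lambda_m\le(1-v)E_m)\le Ce^{-cR_m^2v^3},\qquad \PP(\lambda_m\ge(1+v)E_m)\le Ce^{-cR_mv^{3/2}}.
\]
If $x\le t$, then $E_{\bar h}=t$ and $\partial_m\log E_m=1/R_m$. We may assume $k=\theta t^{1/3}\ge4$. Take $m=\lceil\bar h+k\rceil$ for the first bound in \eqref{tails}. For the second we may assume $k\le\bar h$, and take $m=\lfloor\bar h-k/2\rfloor$. In both cases we can use $v=ck/R_m$, and $R_m\le Ct$, so \eqref{tails} follows. For $x>t$ use $0\le h_t(x)\le h_t(\lfloor t\rfloor)$. The moment bound follows because $h_t(x)$ is also dominated by a Poisson variable of mean $t$.

Now let $q>0$. Borodin and Olshanski \cite{BO} proved that for $\zeta>0$
\[
\EE\prod_{i\ge0}\big(1+\zeta q^{h_t^q(x)+i}\big)^{-1}=\EE\prod_{i\ge0}\big(1+\zeta q^{X_i}\big)^{-1},
\]
where the integers $0\le X_0<X_1<\cdots$ form a discrete Laguerre ensemble whose law depends only on $t$ and $x$. Letting $q\to0$ shows that $X_0$ has the law of $h_t^0(x)$. Take independent variables $\xi_i$ with $\PP(\xi_i>v)=(1+q^{-v})^{-1}$, and put $\xi_*=\min_i(i+\xi_i)$. The identity says that $h^q_t(x)+\xi_*$ has the law of $\min_i(X_i+\xi_i)$, which lies between $X_0+\xi_*$ and $X_0+\xi_0$. Since $\xi_0$ and $\xi_*$ have all moments, the lemma follows.
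\end{proof}

We mostly use the following consequence. If $x'-x\ge ct^{2/3}$ and both points are within $Ct^{2/3}$ of $w$, then
\begin{equation}\label{dens}
\|\den_{h_t}[x,x']-\varrho(w/t)\|_{L^p}\le Ct^{-1/3}.
\end{equation}

\subsection{The basic coupling of the TASEP}
Attach a rate one Poisson clock to each $x$, and when it rings replace $h(x)$ by $\min(h(x-1),h(x+1)+1)$. This runs the TASEP from all initial profiles at once. Let $G_u(z,y)$ be the height at $y$, after time $u$, from the initial profile $(z-\cdot)^+$. The update commutes with minima and with adding constants. Hence the height at time $u$ from an arbitrary $h\in\cY$ is
\begin{equation}\label{var}
y\mapsto\min_{z\in\ZZ}\big(h(z)+G_u(z,y)\big).
\end{equation}
For $z>z'$ the difference $G_u(z,y)-G_u(z',y)$ counts second class particles to the right of $y$, so it is nonincreasing in $y$.

We need the single-time shift invariance of the colored TASEP. It is the TASEP limit of \cite[Theorem 1.2]{BGW}; see also \cite{Zh}. Suppose that $z_1\le\dots\le z_n$ and $y_1\ge\dots\ge y_n$, and that these inequalities persist when one pair $(z_i,y_i)$ is replaced by $(z_i+1,y_i+1)$. Then this replacement preserves the joint law of the variables $G_u(z_j,y_j)$.

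For distinct pairs, repeatedly shifting the last pair with minimal $z_i$ makes all the $z_i$ equal. Therefore, if $k$ has the law of $h_u^0$, then for $x,y\in\ZZ$ and $\ell\ge0$
\begin{equation}\label{shift}
\big((G_u(z,y+\ell))_{z<x},\,(G_u(z,y))_{z>x}\big)\overset{d}{=}\big((k(y+\ell-z))_{z<x},\,(k(y-z))_{z>x}\big).
\end{equation}

\subsection{The Airy line ensemble}
Let $\cP_1>\cP_2>\cdots$ be the parabolic Airy line ensemble \cite{PS,CH}, with $\cP_1(x)=\mathcal A(x)-x^2$. Let $B$ be a Brownian motion on $[-r,r]$ with $B(-r)=0$ and variance $2$ per unit time. The law of $\cP_1-\cP_1(-r)$ is absolutely continuous with respect to that of $B$ \cite{CH}. By the lower tail bound for the number of Airy points in a half-line \cite[Theorem 1.4]{CG},
\begin{equation}\label{third}
\PP(\cP_3(x)\le-M)\le C\exp(-cM^{2.9})\qquad\text{for } |x|\le r,\ M\ge1.
\end{equation}

Define $\Phi_y\in L^2(0,\infty)$ by
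\begin{equation}\label{Phi}
\Phi_y(\lambda)=e^{-2r^3/3-r(y+\lambda)}\mathrm{Ai}(y+\lambda+r^2)=\frac1{2\pi\iota}\int_{\kappa+\iota\mathbb R}e^{\zeta^3/3-r\zeta^2-(y+\lambda)\zeta}\,d\zeta,
\end{equation}
where $\iota=\sqrt{-1}$ and $\kappa>r$ is arbitrary. Write $u\otimes v$ for the operator with kernel $u(\lambda)v(\lambda')$. Let $-r=x_0<\dots<x_n=r$, and let $\mathsf v_j:\mathbb R\to[0,1]$ be measurable and equal to $1$ on a left half-line. Then
\begin{equation}\label{BCR}
\EE\prod_{i,j}\mathsf v_j(\cP_i(x_j))=\det\Big(I-\EE\int_{\mathbb R}\Big[1-\prod_j\mathsf v_j(y+B(x_j))\Big]\Phi_y\otimes\Phi_{y+B(r)}\,dy\Big).
\end{equation}
This is the path-integral formula of \cite{BCR} for the Airy line ensemble. To bring it to this form, factor the Airy kernel through $L^2(0,\infty)$, and use that the kernel of $\exp((x'-x)(\partial_y^2-y))$ at $(y+x^2,y'+x'^2)$ is the transition density of $B$ times $\exp(xy-x'y'+\frac23(x^3-x'^3))$.

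\section{Proof of Theorem \ref{TMain}}\label{S3}

In this section we state our two main estimates and deduce the theorem from them.

\begin{proposition}\label{PA}
Fix $q\in(0,1)$, $\alpha\in(-1,1)$ and $r>0$, and let $\Lambda=\{y\in\ZZ:|y-\alpha t|\le rt^{2/3}\}$. For all large $t$ and every bounded $\Psi:\cY\to\mathbb R$ with $|\Psi(h)-\Psi(g)|\le\max_\Lambda|h-g|$,
\[
|\EE\Psi(h_t^q)-\EE\Psi(h_t^0)|\le C\log t.
\]
\end{proposition}

For the second estimate put
\[
\epsilon=(\chi^2N)^{-1/3},\qquad a_N=\Big\lfloor\alpha N-\frac{2r}{\chi\epsilon^2}\Big\rfloor,\qquad b_N=\Big\lceil\alpha N+\frac{2r}{\chi\epsilon^2}\Big\rceil,
\]
and $\mathsf y(x,m)=\epsilon(\rho^2N-\rho(x-\alpha N)-m)$. Given a function $h$ on the integers of $[a_N,b_N]$, define $\hat h\in C[-r,r]$ by interpolating $\mathsf y(x,h(x))$ linearly and mapping $[a_N,b_N]$ affinely onto $[-r,r]$.

\begin{proposition}\label{PT}
For all large $N$ and every bounded $1$-Lipschitz $\Psi:C[-r,r]\to\mathbb R$,
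\[
|\EE\Psi(\hat h_N^0)-\EE\Psi(\cP_1)|\le C\epsilon\log N.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{TMain}]
Height functions are $1$-Lipschitz, so $f_N(2\chi^{1/3}x)-x^2=\hat h_N^q(x)+O(\epsilon)$ uniformly on $[-r,r]$. By Proposition \ref{PA}, the bound of Proposition \ref{PT} also holds for $\hat h^q_N$. Since $r$ is arbitrary, part (1) follows from Kantorovich--Rubinstein duality.

Part (2) follows from the classical Erd\H os--R\'enyi argument. The function $f_N$ is Lipschitz with constant $C_*N^{1/3}$. Consider a grid in $[-r,r]$ of mesh $\theta N^{-2/3}\log N$. With probability tending to one, some increment of a Brownian motion along this grid exceeds $c_*\sqrt\theta N^{-1/3}\log N$, where $c_*>0$ does not depend on $\theta$. By absolute continuity the same holds for $\mathcal A(\cdot/(2\chi^{1/3}))$, with another $c_*$. All increments of $f_N$ along the grid are at most $C_*\theta N^{-1/3}\log N$. It remains to choose $\theta$ with $C_*\theta<c_*\sqrt\theta$.
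\end{proof}

\section{Basic lemmas}\label{S4}

Here we collect the tools for Proposition \ref{PA}. Fix $s>0$, write $\mu=\mu_s$, and for $h\in\cY_x$ set
\[
\nu_x(h)=\mu(h)-\mu(h^x),\qquad \nu_x[F]=\sum_{h\in\cY_x}\nu_x(h)F(h).
\]
Note that $\nu_x[1]=\EE(\eta_x-\eta_{x+1})$, and so $\sum_x\nu_x[1]=1$.

\subsection{Monotonicity of the law of the ASEP}

\begin{lemma}\label{LMon}
For $q\in[0,1)$ we have $\nu_x\ge0$. For $q\in(0,1)$, $x\ne y$ and $h\in\cY_x\cap\cY_y$ we have $\nu_x(h)\ge\nu_x(h^y)$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $P_s^*$ be the transition kernel of the process on $\cY$ that is lowered at rate $1+\beta$ and raised at rate $\beta$. Every $h$ can be raised at exactly one more site than it can be lowered. So the total jump rate of this process is that of the ASEP minus one, and reversing trajectories gives
\begin{equation}\label{rev}
\mu(h)=e^{-s}P_s^*(h,h_0).
\end{equation}
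The basic coupling preserves the order of height functions, and $h_0$ is the smallest one. Thus $\mu$ is nonincreasing, which is the first claim.

\smallskip\noindent\textbf{Step 2.} For $h,g\in\cY$ put $\Delta=g-h$ and
\[
W(h,g)=\prod_{z:\ \Delta(z)=\Delta(z-1)+1}\big(1-q^{\Delta(z)}\big).
\]
This is the Hall--Littlewood weight of \cite{CD}, written with the up-steps of $\Delta$. It lies in $[0,1]$ and vanishes unless $g\ge h$. We claim that
\begin{equation}\label{eig}
\mu(h)=e^{-s}\sum_gW(h,g)\mu(g).
\end{equation}
The commutation relation behind this identity is of the Yang--Baxter type used in \cite{BBW}. We check it directly.

Fix $x$ and let $n=\Delta(x-1)$. If one of the two profiles has occupation pattern $00$ or $11$ at the sites $x,x+1$, then raising or lowering the other at $x$ does not change $W$. In the remaining cases, the factors with $z\in\{x,x+1\}$ have the following product:
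\begin{equation}\label{table}
\begin{array}{c|cc}
 & g:10 & g:01\\ \hline
h:10 & 1 & 1-q^{n+1}\\
h:01 & 1-q^n & 1
\end{array}
\end{equation}
Let $h$ move by $01\to10$ at rate $1$ and back at rate $q$, or let $g$ move by $10\to01$ at rate $1$ and back at rate $q$. Either generator transforms \eqref{table} into the matrix with rows $(-q^{n+1},q^{n+2})$ and $(q^n,-q^{n+1})$. Hence $W$ is a duality function between $P^*$ and the ASEP. It is bounded, and the expected jump rates are bounded on compact time intervals, so
\[
\sum_{h'}P^*_s(h,h')W(h',h_0)=\sum_gW(h,g)\mu(g).
\]
Since $W(h',h_0)=\mathbf 1\{h'=h_0\}$, equation \eqref{rev} gives \eqref{eig}.

\smallskip\noindent\textbf{Step 3.} By \eqref{table}, for $h\in\cY_x$ and summable $F$,
\[
\sum_g\big(W(h,g)-W(h^x,g)\big)F(g)=\sum_{g\in\cY_x}W(h,g)q^{\Delta(x)}\big(F(g)-qF(g^x)\big).
\]
If $h\in\cY_x\cap\cY_y$ then $|x-y|\ge2$, and moves at $x$ and $y$ affect different factors of $W$. Put $\Theta(h)=\nu_x(h)-\nu_x(h^y)$. Applying the last identity at both sites in \eqref{eig}, we get
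\[
\Theta(h)=e^{-s}\sum_{g\in\cY_x\cap\cY_y}W(h,g)q^{\Delta(x)+\Delta(y)}\Big[q^2\Theta(g)+q(1-q)\big(\nu_x(g)+\nu_y(g)\big)+(1-q)^2\mu(g)\Big].
\]
Together with \eqref{eig} and Step 1, this shows that a bound $\Theta\ge-\theta\mu$ on $\cY_x\cap\cY_y$, with $\theta\ge0$, improves itself to $\Theta\ge-q^2\theta\mu$. By Step 1 the bound holds with $\theta=1$. Iterating gives $\Theta\ge0$.
\end{proof}

We use Lemma \ref{LMon} through the FKG inequality. The profiles with prescribed values outside some disjoint open intervals form a finite distributive lattice, in which any two ordered elements are joined by a sequence of raises. Under the uniform measure, the occupation variables in each interval form a uniformly shuffled string, independently for different intervals. We call these \emph{uniform bridges}. By FKG, a nonincreasing weight on this lattice gives a measure that is stochastically below the uniform bridges. This applies to $\mu$, and to $\nu_x$ when the values at $x-1,x,x+1$ are among those prescribed.

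\subsection{The mass of $\nu_x$ on a block}
Let $s\ge1$, $m=\lceil s^{2/3}\rceil+1$, $w\in\ZZ$ and $J=[w,w+m]\cap\ZZ$. For $x\in J$ put
\[
\tau_-(x)=\den_h[w-m,x-1],\qquad \tau_+(x)=\den_h[x+1,w+2m],
\]
and define
\[
Z_J(h)=\max_{x\in J}\big(\tau_-(x)-\varrho(w/s)\big)^++\max_{x\in J}\big(\varrho(w/s)-\tau_+(x)\big)^+.
\]

\begin{lemma}\label{LBlock}
Uniformly in $s\ge1$ and $w\in\ZZ$ we have $\sum_{x\in J}\nu_x[(1+\sqrt mZ_J)^5]\le Cs^{-1/3}$.
\end{lemma}
\begin{proof}
Let $F=(1+\sqrt mZ_J)^5$ and let $h$ have law $\mu$. Given $h$ outside $(w-m,z)$, the mean of $h(z-1)$ is at most its mean for the uniform bridge. So $\den_h[w-m,z]$ is a submartingale as $z$ decreases. Likewise $\den_h[z,w+2m]$ is a supermartingale as $z$ increases. Doob's inequality and \eqref{dens} give $\EE F^2\le C$.

Raising $h$ at a site $x\in(w-m,w+2m)$ does not increase $F$. For such $x$,
\[
0\le\nu_x[F]\le\sum_{h\in\cY_x}\big(\mu(h)F(h)-\mu(h^x)F(h^x)\big)=\EE[(\eta_x-\eta_{x+1})F].
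\]
Multiply by the piecewise linear function that equals $1$ on $J$ and $0$ at $w-m$ and $w+2m$, and sum by parts. This gives
\[
\sum_{x\in J}\nu_x[F]\le\EE\big[F\cdot\big(\den_h[w-m,w]-\den_h[w+m,w+2m]\big)\big].
\]
The right side is at most $Cs^{-1/3}$ by Cauchy--Schwarz and \eqref{dens}.
\end{proof}

\subsection{A ballot estimate}

\begin{lemma}\label{LBallot}
Fix $\delta>0$ and let $\rho_*\in[\delta,1-\delta]$. Let $(\zeta_i)$ and $(\eta_i)$ be independent uniformly shuffled $0$--$1$ strings of lengths at least $n$, with proportions of ones $\sigma$ and $\tau$. Put $S_j=\sum_{i\le j}(\zeta_i-\eta_i)$. With constants depending only on $\delta$,
\[
\PP(S_1,\dots,S_n\ge0)\le C\big(n^{-1/2}+|\sigma-\rho_*|+(\sigma-\tau)^+\big)\exp\big(-cn[(\tau-\sigma)^+]^2\big).
\]
\end{lemma}
\begin{proof}
Hoeffding's inequality for sampling without replacement \cite{Hoe} gives
\[
\PP\big(S_n\ge n(\sigma-\tau)+v\big)\le e^{-v^2/n},\qquad v\ge0.
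\]
This proves the lemma if $|\sigma-\rho_*|\ge\delta/4$ or $\tau-\sigma\ge\delta/4$. Otherwise $\sigma$ and $1-\tau$ are at least $\delta/2$. Two more applications of Hoeffding's inequality show that the number $U$ of steps $+1$ among the first $n$ is at least $cn$, except with probability $Ce^{-cn}$. The steps are exchangeable. By the ballot theorem, the conditional probability of our event given $U$ and $S_n$ is $(S_n+1)^+/(U+1)$. So its probability is at most $Cn^{-1}\EE(S_n+1)^++Ce^{-cn}$, and the tail bound for $S_n$ finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{PA}}\label{S5}

There are three steps. The first reduces the proposition to the estimate \eqref{goal}. The second bounds the contribution to \eqref{goal} of one site and one piece of $\Lambda$, and the third sums these bounds.

\smallskip\noindent\textbf{Step 1.} Let $\Psi_u(h)$ be the mean of $\Psi$ after running the TASEP from $h$ for time $u$. Throughout, $u=t-s$. The generator of the ASEP is that of the TASEP plus $\beta$ times the generator that raises and lowers at rate one. Hence
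\[
\frac{d}{ds}\sum_h\mu_s(h)\Psi_u(h)=\beta\sum_x\sum_{h\in\cY_x}\nu_x(h)\big(\Psi_u(h^x)-\Psi_u(h)\big).
\]
Differentiation is allowed because $\Psi$ is bounded and the number of possible jumps has Poisson tails. By \eqref{var}, the evolutions of $h$ and $h^x$ differ by at most one. They differ at $y$ only if $x$ is the unique minimizer of $h+G_u(\cdot,y)$. For $A\subset\ZZ$, let $\pi_x^A(h)$ be the probability that they differ somewhere in $A$, and put $\Sigma(s)=\sum_x\nu_x[\pi_x^\Lambda]$. Then
\[
|\EE\Psi(h_t^q)-\EE\Psi(h_t^0)|\le\beta\int_0^t\Sigma(s)\,ds.
\]
Since $\Sigma\le1$, it suffices to prove that for $s,u\ge1$
\begin{equation}\label{goal}
\Sigma(s)\le Cs^{-1/3}\min(s,u)^{-2/3}+Ce^{-c\min(s,u)}.
\end{equation}

Put $m=\lceil s^{2/3}\rceil+1$, $\ell=\lceil u^{2/3}\rceil$ and $n=\min(m-1,\ell)$. Cover $\Lambda$ by the intervals $[y,y+\ell]$ with $y\in\Lambda'=\Lambda\cap(\min\Lambda+\ell\ZZ)$. Comparing the first particle and the first hole with Poisson processes shows that the sum of $\nu_x[1]=\EE(\eta_x-\eta_{x+1})$ over $|x|>2(1+\beta)s$ is at most $Ce^{-cs}$. Likewise, a change at $x$ spreads further than $2u$ with probability at most $Ce^{-cu}$. Up to the last term of \eqref{goal}, $\Sigma(s)$ is therefore bounded by the sum of $\nu_x[\pi_x^{[y,y+\ell]}]$ over the pairs
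\begin{equation}\label{pairs}
y\in\Lambda',\qquad |x|\le2(1+\beta)s,\qquad |y-x|\le4u.
\end{equation}

\smallskip\noindent\textbf{Step 2.} Fix such a pair and a block $J=[w,w+m]$ containing $x$, with $w\in m\ZZ$. Put
\[
\bar\tau=\varrho(x/s),\qquad\bar\sigma=\varrho((y-x)/u),\qquad\rho_*=\varrho(y/t),\qquad d=|\bar\sigma-\bar\tau|.
\]
The number $y/t$ is bounded away from $\pm1$ and is a convex combination of the bounded numbers $x/s$ and $(y-x)/u$. So $\rho_*$ is bounded away from $0$ and $1$, it lies between $\bar\sigma$ and $\bar\tau$, and $d\ge c|x/s-(y-x)/u|$. As $n^{3/2}\ge su/t$, we get
\begin{equation}\label{dlow}
\sqrt n\,d\ge c|x-ys/t|/n.
\end{equation}

Suppose that $x$ is the unique minimizer of $h+G_u(\cdot,y')$ for some $y'\in[y,y+\ell]$. By the monotonicity noted after \eqref{var}, the function $h+G_u(\cdot,y)$ is strictly larger at all $z>x$ than at $x$, and $h+G_u(\cdot,y+\ell)$ is strictly larger at all $z<x$ than at $x$. Both have increments in $\{-1,0,1\}$. So the first attains its minimum over $z>x$ at $x+1$, and the second attains its minimum over $z<x$ at $x-1$. By \eqref{shift}, $\pi_x^{[y,y+\ell]}(h)$ is at most the probability that for all $1\le j\le n$
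\begin{equation}\label{event}
\begin{split}
h(x+1+j)+k(y-x-1-j)&\ge h(x+1)+k(y-x-1),\\
h(x-1-j)+k(y-x+\ell+1+j)&\ge h(x-1)+k(y-x+\ell+1),
\end{split}
\end{equation}
where $k$ has the law of $h_u^0$.

Give $h$ the weight $\nu_x$, and prescribe it outside $(w-m,x-1)\cup(x+1,w+2m)$. Prescribe $k$ outside the interiors of
\[
[y-x-1-\ell,\,y-x-1]\quad\text{and}\quad[y-x+\ell+1,\,y-x+2\ell+1],
\]
and let $\sigma_+$ and $\sigma_-$ be its densities on these two intervals, in this order. The event \eqref{event} is increasing in the remaining values of $h$ and $k$. By Lemma \ref{LMon} and FKG, its conditional probability is at most its probability for four independent uniform bridges.

For these bridges the two lines of \eqref{event} are independent. Apply Lemma \ref{LBallot} to the first line with $(\sigma_+,\tau_+(x),\rho_*)$, and to the second with $(1-\sigma_-,1-\tau_-(x),1-\rho_*)$. Set
\[
\Xi=Z_J+m/s+|\sigma_+-\bar\sigma|+|\sigma_--\bar\sigma|.
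\]
Then $|\sigma_\pm-\rho_*|\le d+\Xi$, and
\[
\sigma_+-\tau_+(x)\le\bar\sigma-\bar\tau+\Xi,\qquad \tau_-(x)-\sigma_-\le\bar\tau-\bar\sigma+\Xi.
\]
The product of the two bounds is therefore at most
\[
\frac Cn\big(1+\sqrt n\,\Xi+\sqrt n\,d\big)^2e^{-cn[(d-\Xi)^+]^2}\le\frac Cn\cdot\frac{(1+\sqrt n\,\Xi)^5}{(1+\sqrt n\,d)^3}.
\]
Here we used $1+\sqrt n\,d\le(1+\sqrt n\,\Xi)(1+\sqrt n(d-\Xi)^+)$. Now $\sqrt n\,m/s\le C$, and $\sqrt n|\sigma_\pm-\bar\sigma|$ has bounded moments by \eqref{dens}. Summing over $h$, averaging over $k$ and using \eqref{dlow}, we obtain
\begin{equation}\label{onepair}
\nu_x\big[\pi_x^{[y,y+\ell]}\big]\le\frac Cn\Big(1+\frac{|x-ys/t|}n\Big)^{-3}\nu_x\big[(1+\sqrt mZ_J)^5\big].
\end{equation}

\smallskip\noindent\textbf{Step 3.} The points $ys/t$ with $y\in\Lambda'$ are within $rm$ of $\alpha s$. If $s\le t/2$ there are boundedly many of them, and otherwise they are at least $n/2$ apart. Since $n\le m$, in both cases
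\[
\sum_{y\in\Lambda'}\Big(1+\frac{|x-ys/t|}n\Big)^{-3}\le C\Big(1+\frac{|x-\alpha s|}m\Big)^{-2}.
\]
Sum \eqref{onepair} over $y$, then over $x$ in each block by Lemma \ref{LBlock}, and then over the blocks. The result is at most $Cn^{-1}s^{-1/3}$, which proves \eqref{goal}. \qed

\section{Proof of Proposition \ref{PT}}\label{S6}

From now on $q=0$. We first state three lemmas, postponing their proofs to Section \ref{S7}, and then prove the proposition.

\subsection{Three key lemmas}
We write $\|\cdot\|_2$ for the $L^2$ norm and $\|\cdot\|_1$ for the trace norm. For a trace class operator $K$ define the multilinear forms
\[
\cD_k(K;u_1,\dots,u_k;v_1,\dots,v_k)=\partial_{z_1}\cdots\partial_{z_k}\det\Big(I-K+\sum_iz_i\,u_i\otimes v_i\Big)\Big|_{z=0}.
\]
If $I-K$ is invertible, this equals $\det(I-K)\det[\langle v_i,(I-K)^{-1}u_j\rangle]$. A determinant is affine in rank one directions, so $\cD_1(K;u;v)=\det(I-K+u\otimes v)-\det(I-K)$.

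For $x,m\in\ZZ$ let $\psi_s(x,m)$ be the coefficient of $w^m$ in the power series $e^{sw}(1-w)^{m+x}$, and let $\phi_s(x,m)=e^{-s}\psi_s(-x,m+x)$. We regard both as functions of $s$. A \emph{path} on an integer interval $[a,b]$ is an integer valued function with increments in $\{0,-1\}$. For any integer valued $g$ on $[a,b]$ put
\[
\mathsf K_g=\sum_{\text{paths }\gamma\not\ge g}\phi(a,\gamma(a))\otimes\psi(b,\gamma(b)).
\]
A term vanishes unless $\gamma(a)\ge-a$ and $\gamma(b)\ge0$, which means $\gamma\ge h_0$. So the sum is finite. We let these kernels act on $L^2(t,\infty)$ after multiplying $\phi_s$ by $e^{\rho s}$ and $\psi_s$ by $e^{-\rho s}$.

\begin{lemma}\label{LExact}
For every path $f$ on $[a,b]$,
\[
\PP(h_t=f\text{ on }[a,b])=\cD_1\big(\mathsf K_{f+1};\phi(a,f(a));\psi(b,f(b))\big).
\]
\end{lemma}

With $s=N+\lambda/(\chi\epsilon)$, define functions of $\lambda>0$ by
\begin{align*}
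\phi^N_y(\lambda)&=\epsilon^{-1}\rho^{-m-1}(1-\rho)^{m+a_N}e^{\rho s}\phi_s(a_N,m),& y&=\mathsf y(a_N,m),\\
\psi^N_y(\lambda)&=\epsilon^{-1}\rho^{m}(1-\rho)^{-m-b_N-1}e^{-\rho s}\psi_s(b_N,m),& y&=\mathsf y(b_N,m).
\end{align*}

\begin{lemma}\label{LAsym}
Let $C_1=2+10r/\chi$. There is $\kappa>\max(r,4)$ such that, with $\omega(y)=e^{-\kappa y/2}+e^{-2\kappa y}$,
\[
\|\phi^N_y-\Phi_y\|_2\le C\epsilon\,\omega(y),\qquad\|\psi^N_y-\Phi_y\|_2\le C\epsilon\,\omega(y)
\]
for all large $N$ and all $y\ge-C_1/\epsilon$ in the respective lattices.
\end{lemma}

We fix this $\kappa$. By \eqref{Phi}, both $\|\Phi_y\|_2$ and $\|\partial_y\Phi_y\|_2$ are at most $Ce^{-\kappa y}\le C\omega(y)$. For $f\in C[-r,r]$ define
\[
K_f=\EE\int_{\min(f-B)}^\infty\Phi_y\otimes\Phi_{y+B(r)}\,dy,\qquad M(f)=\max(1,-\min f),\qquad V(f)=\|f-f(-r)\|.
\]
Let $\mathsf a(f)$ be the supremum of $|\cD_k(K_f;u;v)|$ over $k\in\{1,2\}$ and unit vectors $u_i,v_i$.

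\begin{lemma}\label{LDet}
For every $f\in C[-r,r]$, with $M=M(f)$ and $V=V(f)$,
\begin{align}
\sup_{\|E\|_1\le2}|\det(I-K_f+E)|&\le\Gamma(f):=\exp(CM^{5/2}),\label{crude}\\
\mathsf a(f)&\le C\exp\big(-M^{2.6}+CV^{1.95}\big).\label{fine}
\end{align}
\end{lemma}

\subsection{Deduction of Proposition \ref{PT}}
We write the law of $\hat h_N$ through a density, compare kernels and then densities on a good set, and finally discard the complement of that set.

\smallskip\noindent\textbf{Step 1.} Let $\gamma$ be a random path on $[a_N,b_N]$ with independent increments, equal to $-1$ with probability $\rho$, and put $B_N=\hat\gamma-\hat\gamma(-r)$. For large $N$ we have $\|B_N\|\le5r/(\chi\epsilon)$. Each exponential moment of $\|B_N\|$ is bounded in $N$. Since $B_N(r)$ has variance $4r+O(\epsilon^2)$, the theorem of \cite{KMT} gives a coupling in which $\Delta_N=\|B_N-B\|$ satisfies
\begin{equation}\label{kmt}
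\PP\big(\Delta_N>C\epsilon(\log N+z)\big)\le Ce^{-z},\qquad z\ge0.
\end{equation}

Let $\mathbb L=\mathsf y(a_N,\ZZ)$, a lattice of mesh $\epsilon$. A path from $(a_N,m)$ to $(b_N,m')$ has random walk probability $\rho^{m-m'}(1-\rho)^{b_N-a_N-m+m'}$. After the change of variables from $s$ to $\lambda$, Lemma \ref{LExact} says that for every rescaled path $g$
\[
\PP(\hat h_N=g)=\epsilon\,\PP(B_N=g-g(-r))\,D_N(g),\qquad D_N(g)=\cD_1\big(K_g^N;\phi^N_{g(-r)};\psi^N_{g(r)}\big),
\]
where
\[
K^N_g=\epsilon\,\EE\sum_{y\in\mathbb L,\ y\ge\min(g-B_N)}\phi_y^N\otimes\psi^N_{y+B_N(r)}.
\]
The Brownian analogue of $D_N$ is $D(f)=\cD_1(K_f;\Phi_{f(-r)};\Phi_{f(r)})$.

\smallskip\noindent\textbf{Step 2.} Let $g$ be a rescaled path, and let $f$ be continuous with $\|f-g\|\le1$ and $M=M(f)\le1/\epsilon$. We claim that
\begin{equation}\label{kern}
\|K_g^N-K_f\|_1\le\delta:=e^{CM}\big(\epsilon\log N+\|f-g\|\big).
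\end{equation}
Evaluate both kernels in the coupling \eqref{kmt}. All indices in $K^N_g$ are at least $-C_1/\epsilon$. We make four replacements in turn: $\phi^N$ and $\psi^N$ by $\Phi$; then $B_N(r)$ by $B(r)$; then the sum by an integral; and finally $\min(g-B_N)$ by $\min(f-B)$. By Lemma \ref{LAsym}, the bounds on $\Phi_y$ and $\partial_y\Phi_y$, and $\omega(y+z)\le\omega(y)e^{2\kappa|z|}$, each replacement costs at most
\[
C\big(\epsilon+\Delta_N+\|f-g\|\big)\exp\big(C(M+\|B\|+\|B_N\|)\big)
\]
in trace norm. Taking expectations proves \eqref{kern}.

For unit vectors $u,v$, the entire function $E\mapsto\cD_1(K_f-E;u;v)$ is bounded by $2\Gamma(f)$ on $\|E\|_1\le1$. Its derivative at $0$ has norm at most $\mathsf a(f)$, because in rank one directions it is given by $\cD_2$. Moreover, the vectors in $D_N(g)$ differ from those in $D(f)$ by at most $C\delta\,\omega(f(\pm r))$. If $\delta\le1/2$, Cauchy's estimates therefore give
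\begin{equation}\label{Ddiff}
|D_N(g)-D(f)|\le e^{CM-\kappa|f(-r)|/2}\big(\mathsf a(f)\delta+\Gamma(f)\delta^2\big).
\end{equation}
By \eqref{fine} we also have, for every continuous $f$,
\begin{equation}\label{Dbound}
|D(f)|\le C\exp\big(-\tfrac12M(f)^{2.6}-\tfrac12\kappa|f(-r)|+CV(f)^{1.95}\big).
\end{equation}

\smallskip\noindent\textbf{Step 3.} Let $\mathbf m$ be the product of Lebesgue measure in $y\in\mathbb R$ and the law of $(B,B_N)$. Put $f=y+B$ and $g=y_N+B_N$, where $y_N$ is the point of $\mathbb L$ with $y\in[y_N,y_N+\epsilon)$. Then $\|f-g\|\le\epsilon+\Delta_N$ and $V(f)=\|B\|$. By Step 1, $D_N(g)\,d\mathbf m$ is a probability measure under which $g$ has the law of $\hat h_N$. With $M_0=(\log N)^{0.39}$, define
\[
\cG_0=\{-M_0\le g\le\log N\},\qquad\cG=\cG_0\cap\{\Delta_N\le\epsilon^{3/4}\}.
\]
On $\cG$ we have $\delta\le\epsilon^{2/3}$ and $e^{CM}\Gamma(f)=N^{o(1)}$, since $0.39\cdot\frac52<1$. By \eqref{Ddiff} and \eqref{fine}, on $\cG$
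\[
|D_N(g)-D(f)|\le C(\epsilon\log N+\Delta_N)\exp\big(-\tfrac12\kappa|y|+C\|B\|^{1.95}\big).
\]
The variable $\|B\|$ has Gaussian tails. By Cauchy--Schwarz, \eqref{kmt} and \eqref{Dbound},
\begin{equation}\label{good}
\int_{\cG}\big(\|g\|\,|D_N(g)-D(f)|+\|f-g\|\,|D(f)|\big)\,d\mathbf m\le C\epsilon\log N.
\end{equation}

\smallskip\noindent\textbf{Step 4.} We claim that
\begin{equation}\label{bad}
\int_{\cG^c}\big(\|g\|D_N(g)+\|f\|\,|D(f)|\big)\,d\mathbf m\le C\epsilon.
\end{equation}
On $\cG^c$ we have $\Delta_N>\epsilon^{3/4}$, or $M(f)\ge M_0-1$, or $\max(|y|,\|B\|)\ge\frac13\log N$. So the second term is controlled by \eqref{kmt} and \eqref{Dbound}, because $0.39\cdot2.6>1$ and $\kappa>4$.

For the first term, \eqref{tails} and a union bound over $[a_N,b_N]$ show that $\cG_0^c$ has mass smaller than any power of $N$ under $D_N(g)\,d\mathbf m$. The same holds for $\cG_0\setminus\cG$ by \eqref{kmt}. Indeed, on $\cG_0$ we have $|y|\le2\log N$, and \eqref{kern} and \eqref{crude} with $f=g$ give $D_N(g)\le N$. Finally $\EE\|\hat h_N\|^2\le C\epsilon^{-2}$, so Cauchy--Schwarz proves \eqref{bad}.

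Let $\Psi$ be bounded and $1$-Lipschitz, with $\Psi(0)=0$ without loss of generality. By \eqref{good} and \eqref{bad},
\[
\Big|\EE\Psi(\hat h_N)-\int_{\mathbb R}\EE\big[\Psi(y+B)D(y+B)\big]\,dy\Big|\le C\epsilon\log N.
\]
The integral does not depend on $N$, and $\hat h_N$ converges in law to $\cP_1$ in $C[-r,r]$ \cite{ACH}. So the integral equals $\EE\Psi(\cP_1)$, which proves the proposition. \qed

\section{Proofs of the three key lemmas}\label{S7}

\subsection{Proof of Lemma \ref{LExact}}
In the first step we show that for every integer valued $g$ on $[a,b]$
\begin{equation}\label{cum}
\PP(h_t\ge g\text{ on }[a,b])=\det(I-\mathsf K_g)_{L^2(t,\infty)}.
\end{equation}
This is a variant of the formula in \cite{MQR}, and we verify it through the Kolmogorov equation, in the spirit of \cite{NQR}. In the second step we take differences.

\smallskip\noindent\textbf{Step 1.} The definitions give
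\begin{align*}
\psi(x,m)&=\psi(x+1,m)+\psi(x+1,m-1),&\partial_s\psi(x,m)&=\psi(x+1,m-1),\\
\phi(x,m)&=\phi(x-1,m)+\phi(x-1,m+1),&\partial_s\phi(x,m)&=-\phi(x-1,m+1).
\end{align*}
For $x,m\ge0$ we have, in terms of Laguerre polynomials,
\[
\psi_s(x,m)=(-1)^mL_m^{(x)}(s),\qquad\phi_s(x,m)=\frac{m!}{(m+x)!}s^xe^{-s}\psi_s(x,m).
\]
Hence $\int_0^\infty\phi_s(x,m)\psi_s(x,m')\,ds=\mathbf 1\{m=m'\}$ for $m,m'\ge h_0(x)$. The case $x<0$ follows from the symmetry between $\phi$ and $\psi$.

By the recurrences, $\mathsf K_g$ does not change when the interval is enlarged without new constraints. Neither side of \eqref{cum} changes when $g$ is replaced by the smallest element of $\cY$ above it. So we assume that $g\in\cY$ and that $g=h_0$ outside $[a+1,b-1]$. For $g=h_0$ both sides equal $1$.

Let $g\ne h_0$, and write $g_x$ for $g$ lowered at $x$. The left side $F_t(g)$ of \eqref{cum} satisfies
\begin{equation}\label{kolm}
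\partial_tF_t(g)=\sum_x\big(F_t(g_x)-F_t(g)\big),\qquad F_0(g)=0,
\end{equation}
where $x$ runs over the sites at which $g$ can be lowered. These equations determine $F_t(g)$ by induction on $\sum(g-h_0)$. We check them for the determinant.

Compute $\partial_s\mathsf K_g(s,s')$ on $[a+1,b]$ and $\partial_{s'}\mathsf K_g(s,s')$ on $[a,b-1]$. We find that $\partial_s+\partial_{s'}$ multiplies the term of a path $\gamma$ on $[a,b]$ by $\eta_b-\eta_{a+1}$, where $\eta_x=\gamma(x-1)-\gamma(x)$. This factor is the number of interior sites where $\gamma$ can be lowered, minus the number where it can be raised. These moves preserve the endpoints, so contributions cancel in pairs, except for the raises that take a path $\gamma\not\ge g$ to a path $\gamma^x\ge g$. Such a raise occurs exactly when $g$ can be lowered at $x$, $\gamma\ge g_x$ and $\gamma\not\ge g$. Hence
\[
(\partial_s+\partial_{s'})\mathsf K_g=\sum_x(\mathsf K_{g_x}-\mathsf K_g).
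\]
Each summand has rank at most one, as its paths split into independent halves at $(x,g(x)-1)$. Translating $(t,\infty)$ to $(0,\infty)$ and differentiating gives the first equation of \eqref{kolm}.

For the second, compute $\mathsf K_g$ on an interval that starts at the first site $a'$ with $g(a')>h_0(a')$. All paths from $(a',h_0(a'))$ then occur in the sum. By orthogonality and the recurrence, $\psi(a',h_0(a'))$ is a left eigenvector of $\mathsf K_g$ on $L^2(0,\infty)$ with eigenvalue $1$. This proves \eqref{cum}.

\smallskip\noindent\textbf{Step 2.} Let $a\le j\le b$, and let $f$ be an integer valued function on $[a,b]$ that is a path on $[a,j]$. Put $u=\phi(a,f(a))$ and $g_j=f+\mathbf 1_{[a,j]}$. Let $v_j$ be the sum of $\psi(b,\gamma(b))$ over the paths $\gamma\ge f$ on $[j,b]$ with $\gamma(j)=f(j)$. We show by induction on $j$ that
\begin{equation}\label{ind}
\PP\big(h_t=f\text{ on }[a,j],\ h_t\ge f\text{ on }[j,b]\big)=\cD_1(\mathsf K_{g_j};u;v_j).
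\end{equation}
The case $j=b$ is the lemma. The case $j=a$ follows from \eqref{cum}, since $\mathsf K_{g_a}-\mathsf K_f=u\otimes v_a$.

If $f(j+1)=f(j)-1$, subtract \eqref{ind} for $f+\mathbf 1_{\{j+1\}}$ from \eqref{ind} for $f$. Both operators equal $\mathsf K_{g_{j+1}}$, and the two vectors $v_j$ differ by $v_{j+1}$, so we get \eqref{ind} for $j+1$. If $f(j+1)=f(j)$, the events for $j$ and $j+1$ coincide and $v_{j+1}=v_j$. Also $\mathsf K_{g_{j+1}}-\mathsf K_{g_j}=u'\otimes v_j$ for some $u'$. This change does not affect $\cD_1$, because $\det(I-K+u\otimes v_j)$ is affine in $u$. \qed

\subsection{Proof of Lemma \ref{LAsym}}
Exchanging $\rho$ and $1-\rho$ turns $\phi^N$ into $\psi^N$, so we treat the latter. Put $X=b_N-\alpha N$. Then $m=\rho^2N-\rho X-y/\epsilon$ and $j:=m+b_N=(1-\rho)^2N+(1-\rho)X-y/\epsilon$. We have
\[
\psi_y^N(\lambda)=\frac1{2\pi\iota(1-\rho)\epsilon}\oint e^{S(w)}\frac{dw}w,\qquad e^{S(w)}=e^{s(w-\rho)}\Big(\frac{1-w}{1-\rho}\Big)^j\Big(\frac\rho w\Big)^m.
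\]
We integrate over $w=w_0e^{\iota\vartheta}$, $|\vartheta|\le\pi$, where $w_0=\rho-\chi\epsilon\kappa$. Note that $S(\rho)=0$ and
\[
S'(w)=\frac{\lambda}{\chi\epsilon}+\frac{-N(w-\rho)^2-X(w-\rho)+y/\epsilon}{w(1-w)}.
\]
For $w=\rho-\chi\epsilon\zeta$ with $1\le|\zeta|\le c/\epsilon$, this gives
\begin{equation}\label{taylor}
S(w)=\zeta^3/3-r\zeta^2-(y+\lambda)\zeta+O\big(\epsilon|\zeta|^4+\epsilon|y||\zeta|^2\big).
\end{equation}
On the circle, $|1-w|^2=(1-w_0)^2+2w_0(1-\cos\vartheta)$, and so
\[
\operatorname{Re}S(w)-S(w_0)\le-w_0(1-\cos\vartheta)\big[N-j^+/(1-w_0)^2\big].
\]
Here $1-w_0=(1-\rho)(1+\rho\epsilon\kappa)$, while $j^+\le(1-\rho)^2N(1+C_2\epsilon)$ with $C_2$ independent of $\kappa$. For large $\kappa$, and then large $N$, the bracket is at least $N\epsilon=(\chi\epsilon)^{-2}$. Using \eqref{taylor} at $\zeta=\kappa$ we get
\begin{equation}\label{gauss}
|e^{S(w)}|\le C\exp\big(-\kappa(y+\lambda)+C\epsilon|y|-c\vartheta^2/\epsilon^2\big).
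\end{equation}

If $|y|>\epsilon^{-1/5}$, then \eqref{gauss} and \eqref{Phi} bound each of $|\psi_y^N(\lambda)|$ and $|\Phi_y(\lambda)|$ by $C\epsilon\,\omega(y)e^{-\kappa\lambda}$. Let $|y|\le\epsilon^{-1/5}$. Deform the contour in \eqref{Phi} to the image of the arc $|\vartheta|\le\epsilon^{4/5}$, continued by two vertical rays. On these rays $\kappa\le\operatorname{Re}\zeta\le\kappa+C\epsilon^{3/5}$. The rays and the rest of the circle contribute at most $C\exp(-\kappa(y+\lambda)-c\epsilon^{-2/5})$. On the arc, \eqref{taylor} shows that the two integrands agree up to a factor $1+O(\epsilon(1+|y|)|\zeta|^4)$. With \eqref{gauss} this gives
\[
|\psi_y^N(\lambda)-\Phi_y(\lambda)|\le C\epsilon(1+|y|)e^{-\kappa(y+\lambda)}\le C\epsilon\,\omega(y)e^{-\kappa\lambda}.
\]
Taking the $L^2$ norm in $\lambda$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{LDet}}
Step 1 proves \eqref{crude}. In Step 2 we bound the minors on the vectors $\Phi_y$ with $y$ far above $f$, where they have a probabilistic meaning. Step 3 extends this bound by analyticity, and Step 4 passes to arbitrary vectors.

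\smallskip\noindent\textbf{Step 1.} The map $y\mapsto\Phi_y$ is entire. Moving the contour in \eqref{Phi} to real part $r+1+|y|^{1/2}$ gives $\|\Phi_y\|_2\le C\exp(C|y|^{3/2})$ for $y\in\mathbb C$. For $y\ge0$, the decay of the Airy function gives $\|\Phi_y\|_2\le C\exp(-cy^{3/2})$.

We have $K_f=\iint p_f(y,z)\,\Phi_y\otimes\Phi_z\,dy\,dz$, where $p_f$ is the transition density of $B$ over $[-r,r]$, restricted to trajectories that do not stay below $f$. These trajectories reach $[-M,\infty)$. By the reflection principle, $p_f(y,z)\le C\exp(-c[(-M-\min(y,z))^+]^2)$. Together with $\|\Phi_y\|_2\le Ce^{-\kappa y}$, this gives for $U\ge2M$
\begin{equation}\label{mass}
\iint_{\mathbb R^2}p_f\|\Phi_y\|_2\|\Phi_z\|_2\le e^{CM},\qquad
\iint_{\mathbb R^2\setminus[-U,U]^2}p_f\|\Phi_y\|_2\|\Phi_z\|_2\le Ce^{-cU^{3/2}}.
\end{equation}

Restrict the integral for $K_f$ to $[-2M,2M]^2$, and replace $\Phi_y$ by its Taylor polynomial in $y$ of degree $n=\lceil C'M^{3/2}\rceil$. By Cauchy's estimate on $|y|=4M$, this changes $\Phi_y$ by at most $2^{-n}\exp(CM^{3/2})$. For large $C'$ we obtain an operator of rank at most $n+1$ within trace distance $C$ of $K_f$. So for $\|E\|_1\le2$, the first $n+1$ singular values of $K_f-E$ are at most $e^{CM}$, and the others have bounded sum. The modulus of the determinant is at most the product of $1+s_i$ over the singular values $s_i$, which proves \eqref{crude}.

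By Cauchy's estimates, $\mathsf a(f)\le\Gamma(f)$. This proves \eqref{fine} when $M$ is bounded. It also proves it when $V>M^{4/3}$, since then $M^{2.6}\le V^{1.95}$. From now on $M$ is large and $V\le Y:=M^{4/3}$. Thus $\min f=-M$ and $\max f<2Y$.

\smallskip\noindent\textbf{Step 2.} For $k\in\{0,1,2\}$ and $y,z\in\mathbb C^k$ put
\[
R_k(y,z)=\cD_k(K_f;\Phi_{y_1},\dots,\Phi_{y_k};\Phi_{z_1},\dots,\Phi_{z_k}).
\]
Let $\mathsf g,\mathsf g':[2Y,\infty)\to[0,1]$ be measurable. In \eqref{BCR}, let $\mathsf v_j$ vanish on $(f(x_j),2Y)$ and equal $1$ elsewhere, except that $\mathsf v_0=\mathsf g$ and $\mathsf v_n=\mathsf g'$ on $[2Y,\infty)$. Refine the partition dyadically. By continuity of paths and \eqref{mass}, the operators converge in trace norm, and we obtain
\[
\det\Big(I-K_f+\iint\mathsf g(y)p^\circ(y,z)\mathsf g'(z)\,\Phi_y\otimes\Phi_z\Big)=\EE\Big[\mathbf 1_{\mathcal E}\prod_{i:\,\cP_i\ge2Y}\mathsf g(\cP_i(-r))\,\mathsf g'(\cP_i(r))\Big].
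\]
Here $p^\circ$ is the transition density over $[-r,r]$ of $B$ killed at $2Y$, and $\mathcal E$ is the event that each curve stays weakly below $f$ or weakly above $2Y$ on $[-r,r]$.

Let $Q_1=[4Y,5Y]$ and $Q_2=[10Y,11Y]$. For Borel sets $A_i,A_i'\subset Q_i$, take $\mathsf g=\sum_{i\le k}\theta_i\mathbf 1_{A_i}$ and $\mathsf g'=\sum_{i\le k}\theta_i'\mathbf 1_{A_i'}$, and compare the coefficients of $\prod_i\theta_i\theta_i'$. This shows that
\[
\int_{y_i\in A_i,\ z_i\in A_i'}R_k(y,z)\det[p^\circ(y_i,z_j)]\,dy\,dz
\]
is the probability of an event on which $\cP_{k+1}\le f$. So the integrand is nonnegative on the box $\mathbf Q=\{y_i,z_i\in Q_i,\ i\le k\}$, and by \eqref{third} its integral there is at most $C\exp(-cM^{2.9})$.

On $\mathbf Q$, the diagonal entries $p^\circ(y_i,z_i)$ are at least $ce^{-Y^2/8r}$ and the other entries are at most $Ce^{-25Y^2/8r}$. Hence the determinant is at least $\exp(-CM^{8/3})$, and
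\begin{equation}\label{box}
|R_0|\le Ce^{-cM^{2.9}},\qquad\int_{\mathbf Q}|R_k|\le Ce^{-cM^{2.9}}\quad(k=1,2).
\end{equation}

\smallskip\noindent\textbf{Step 3.} Put $Y_1=M^{1.8}$, $Y_2=M^{1.85}$ and $n=\lceil M^{2.8}\rceil$, and let $\mathbb D(U)$ be the polydisc of radius $U$ about $0$. By Step 1, the entire function $R_k$ is bounded by $e^n$ on $\mathbb D(Y_2)$. Its Taylor polynomial $T$ of total degree $n$ therefore satisfies $|R_k-T|\le(eU/Y_2)^n$ on $\mathbb D(U)$ for $U\le Y_2/2$.

The supremum of $|T|$ on $\mathbb D(Y)$ is at most $C^n$ times its average on $\mathbf Q$, as one sees by rescaling by $Y$ and expanding in Legendre polynomials. Its supremum on $\mathbb D(Y_1)$ is larger by a factor of at most $(Y_1/Y)^n$. By \eqref{box}, for large $M$,
\begin{equation}\label{spread}
\sup_{\mathbb D(Y_1)}|R_k|\le\Big(\frac{CY_1}Y\Big)^n\Big[e^{-cM^{2.9}}+\Big(\frac{CY}{Y_2}\Big)^n\Big]+\Big(\frac{eY_1}{Y_2}\Big)^n\le e^{-n}.
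\end{equation}

\smallskip\noindent\textbf{Step 4.} Write $K=K_f$, with transpose $K^{\mathsf T}$, and let $u_i,v_i$ be unit vectors. The vectors $Ku_i$ and $K^{\mathsf T}v_i$ are integrals of the $\Phi_y$. By multilinearity, $\cD_k(K;Ku;K^{\mathsf T}v)$ is an integral of $R_k$ against $2k$ copies of $p_f$. Where all variables lie in $[-Y_1,Y_1]$ we use \eqref{spread}. Elsewhere we use $\mathsf a(f)\le\Gamma(f)$ and \eqref{mass}. For $k\le2$ this gives
\[
|\cD_k(K;Ku;K^{\mathsf T}v)|\le e^{CY_1-n}+e^{CM^{5/2}-cY_1^{3/2}}\le Ce^{-cM^{2.7}}.
\]
Finally, insert $(I-K)^{-1}=I+K+K(I-K)^{-1}K$ into the determinantal expression for $\cD_k(K;u;v)$ and expand. We obtain a bounded number of terms $\cD_j(K;Ku';K^{\mathsf T}v')$, where $j\le k$ and $u',v'$ are subfamilies of $u,v$. Their coefficients are products of entries $\langle v_i,(I+K)u_{i'}\rangle$, and so are at most $e^{CM}$ in modulus. By continuity in $K$, this expansion also holds when $I-K$ is not invertible. Hence $\mathsf a(f)\le C\exp(-cM^{2.7})$, which implies \eqref{fine}. \qed

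\end{document}
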